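\documentclass[letterpaper,reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\p{\partial}
\def\pb{\bar\partial}
\def\Om{\Omega}
\def\R{\mathbb{R}}
\def\vt{\vartheta}
\def\dive{\operatorname{div}}
\def\Sch{\operatorname{Sch}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\step}[1]{\smallskip\noindent\underline{#1}.\ }
\newcommand{\idea}[1]{\smallskip\noindent$\bullet$ \underline{\textsl{#1}}\par}

\begin{document}

\title{The Maximal Speed of Receding Contact Lines: 2D Stokes Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

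\begin{abstract}
We prove the dynamic wetting transition for a viscous liquid withdrawn from a 2D channel. The model is the Stokes system with surface tension, Navier slip of length $\lambda$, and a dynamic law for the contact angle. For every equilibrium angle $\theta_e\in(0,\pi)$, the supremum $U_c(\lambda)$ of the capillary numbers at which a meniscus can recede steadily satisfies
\[
\lim_{\lambda\to0}U_c(\lambda)\log\frac1\lambda=\int_0^{\theta_e}\frac{\theta-\sin\theta\cos\theta}{2\sin\theta}\,d\theta .
\]
Above this threshold there is no steady solution of any shape, at any speed. Below it we construct solutions, and they obey the Cox--Voinov law. The proof rests on a maximum principle for the stream function that is independent of the geometry of the free surface, and on a compactness argument in conformal coordinates.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

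\section{Introduction}

\subsection{Problem Formulation}

Let $\Pi=\R\times(0,2)$ be a channel, with coordinates $(x,y)$. The free surface $\Gamma$ is a simple arc in $\Pi$ that joins the lower wall to the upper wall, and its endpoints are the contact points. The liquid fills the component $\Om$ of $\Pi\setminus\Gamma$ that contains all points with large $x$. We write $\Sigma_s$ for the wetted part of the walls, $n$ for the outward unit normal, $\tau$ for a unit tangent, and $\kappa$ for the curvature of $\Gamma$, positive where $\Om$ is convex.

We use units in which the half-width, the viscosity and the surface tension equal one, and we neglect inertia and gravity. Suppose that the meniscus travels toward $x=+\infty$ with constant speed $U$. Then $U$ is the capillary number. The contact points recede if $U>0$ and advance if $U<0$. In the frame of the meniscus, the velocity $u$ and the pressure $p$ satisfy
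\begin{equation}\label{eq:main}
\left\{
\begin{aligned}
&\dive S=0,\quad \dive u=0 &&\text{in }\Om,\\
&Sn=-\kappa n &&\text{on }\Gamma,\\
&u\cdot n=0 &&\text{on }\p\Om,\\
&u_1+U+\lambda\,\p_nu_1=0 &&\text{on }\Sigma_s,\\
&u\to U\nabla^\perp\psi_P &&\text{as }x\to+\infty,\\
&\mathscr W(-U)=\cos\theta_e-\cos\theta_0 &&\text{at both contact points}.
\end{aligned}
\right.
\end{equation}
Here $S=-pI+\nabla u+\nabla u^T$ is the stress, $\lambda>0$ is the slip length, $\nabla^\perp=(-\p_y,\p_x)$, and
\[
\psi_P=\frac{(y-1)^3-(y-1)}{2+6\lambda}
\]
is the stream function of the Poiseuille flow with zero flux. The contact angle $\theta_0$ and its equilibrium value $\theta_e\in(0,\pi)$ are measured through the liquid. The response function $\mathscr W$ is an increasing homeomorphism of $\R$ with $\mathscr W(0)=0$. Thus \eqref{eq:main} describes the traveling waves of the Stokes model in \cite{GT18} without gravity. Its boundary conditions are those of \cite{GT24,GTWYZ}; see \cite{RE} for their physical origin.

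\begin{definition}\label{def:sol}
A domain $\Om$ as above is \emph{admissible} if $\Gamma$ is $C^1$ up to its endpoints, is locally $C^{2,\alpha}$ between them for some $\alpha\in(0,1)$, and meets the walls at angles in $(0,\pi)$. A \emph{steady solution} is an admissible domain together with a solution $(u,p)$ of \eqref{eq:main} with the following regularity: $(u,p)\in C^{1,\alpha}\times C^\alpha$ up to the boundary away from the contact points, $\nabla u,p\in L^q$ near the contact points for some $q>2$, and the convergence at infinity holds in $C^1$.
\end{definition}

The integrability required at the contact points is implied by the $W^{2,q_+}\times W^{1,q_+}$ regularity of \cite{GTWYZ}. The definition contains no quantitative bound, and $\Gamma$ need not be a graph in any direction.

A basic experimental fact about wetting is that a contact line can recede only up to a critical speed. Beyond that speed it falls behind and a film is deposited; see the review \cite[Snoeijer-Andreotti]{SA}. The theoretical explanation starts from the wedge flows of \cite[Moffatt]{Mo} and \cite[Huh-Scriven]{HS}. From these, \cite[Voinov]{V} and \cite[Cox]{C} derived formally the relation
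\begin{equation}\label{eq:G}
G(\theta_{app})=G(\theta_e)-U\log\frac1\lambda,\qquad G(\theta):=\int_0^\theta\frac{t-\sin t\cos t}{2\sin t}\,dt,
\end{equation}
for the apparent contact angle. The criterion of \cite[Derjaguin-Levi]{DL} places the transition where $\theta_{app}$ vanishes. An energy argument for the existence of a maximal speed is due to \cite[de Gennes]{dG}. The matched asymptotic analysis is due to \cite[Eggers]{E04,E05} and \cite[Chan-Snoeijer-Eggers]{CSE}. These arguments are formal, and they assume a slowly varying interface of a prescribed form.

The rigorous theory of the hydrodynamic equations is perturbative. Steady flows with moving contact points are constructed by \cite[Kr\"oner]{K} and \cite[Solonnikov]{Sol}. Static menisci are shown to be stable in 2D by \cite[Guo-Tice]{GT18,GT24}, and the corresponding global solutions of the Navier--Stokes problem are constructed by \cite[Guo-Tice-Wu-Yang-Zheng]{GTWYZ}. A priori decay estimates in 3D are obtained by \cite[Guo-Tice-Yang]{GTY}. Local well-posedness for a small fixed angle is proved by \cite[Gnann-Kn\"upfer-Lam-Masmoudi-Sauer]{GKLMS}. For traveling waves of the thin-film equation, contact line asymptotics of the type \eqref{eq:G} are proved by \cite[Giacomelli-Gnann-Otto]{GGO} and \cite[Gnann-Wisse]{GW}.

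These results leave open whether the model itself predicts the transition. The matter is not settled by the breakdown of an asymptotic expansion, since a steady meniscus of some other shape might still exist. The purpose of this paper is to prove that the transition occurs, and to find its speed. To our knowledge this is the first such result for the hydrodynamic equations.

\subsection{Main Theorem}

The function $G$ in \eqref{eq:G} is an increasing bijection from $(0,\pi)$ to $(0,\infty)$, and $G(\theta)\sim\theta^3/9$ as $\theta\to0$.

\begin{theorem}\label{thm:main}
Fix $\theta_e\in(0,\pi)$ and $\mathscr W$. For every $\varepsilon\in(0,G(\theta_e))$ and $\Lambda_0>0$ there is $\lambda_0>0$ such that the following hold for $0<\lambda<\lambda_0$.
\begin{enumerate}
\item If $U\log(1/\lambda)\ge G(\theta_e)+\varepsilon$, then \eqref{eq:main} has no steady solution.
\item If $-\Lambda_0\le U\log(1/\lambda)\le G(\theta_e)-\varepsilon$, then \eqref{eq:main} has a steady solution whose free surface is a graph $x=X(y)$, symmetric about $y=1$, with $X(0)=0$. If $\lambda\to0$ and $U\log(1/\lambda)\to\Lambda$, these graphs converge in $C^2_{loc}(0,2)$ to the circular arc that meets the walls at the angle $\theta_{app}$ given by $G(\theta_{app})=G(\theta_e)-\Lambda$.
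\end{enumerate}
In particular, $U_c(\lambda):=\sup\{U:\eqref{eq:main}\text{ has a steady solution}\}$ satisfies
\[
\lim_{\lambda\to0}U_c(\lambda)\log\frac1\lambda=G(\theta_e).
\]
\end{theorem}

\begin{remark}
The limit does not depend on $\mathscr W$. The contact law by itself bounds the speed only by a constant, whereas $U_c\to0$, so the transition is a hydrodynamic effect. Since $\Lambda_0$ is arbitrary, advancing contact points have no transition at speeds of order $1/\log(1/\lambda)$.
\end{remark}

\begin{remark}
The theorem concerns steady solutions without inertia or gravity, and it determines $U_c$ to leading order. It does not describe the unsteady motion above the threshold.
\end{remark}

\subsection{Methodology}

The main difficulty is part (1), where nothing is known in advance about $\Gamma$. It may have necks, overhangs or long films, so elliptic estimates near $\Gamma$ are not available.

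\idea{A maximum principle independent of the geometry}
Write $u=U\nabla^\perp\psi$. Miranda \cite{Mi} observed that $Q(\psi)=|\nabla\psi|^2-\psi\Delta\psi$ is subharmonic when $\psi$ is biharmonic. Our starting point is that, for a steady flow, the absence of tangential stress on $\Gamma$ gives the Neumann condition $\p_nQ=0$. On the walls, the slip condition gives $\p_nQ$ a favorable sign. Hence $Q\le1$ in every admissible domain. The comparison argument of Ahlfors \cite{Ah} then bounds $\psi$ by the distance to the boundary.

\idea{A monotone contact angle}
Let $A$ be the Airy stress function. On the lower wall, $c=\p_yA$ equals $\cos\theta_0$ at the contact point, and its derivative is the friction force. The maximum principle shows that $c$ is increasing when $U>0$. This function plays the role of the cosine of a scale-dependent contact angle, and it is defined however irregular $\Gamma$ may be.

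\idea{Conformal compactness}
We map a strip onto $\Om$ and rescale along the wall. Koebe's theorems provide compactness. The boundary conditions on $\Gamma$ survive the limit because they can be expressed through holomorphic functions. For this we use the classical complex form of steady free-surface Stokes flow \cite{Ga,Ri}. When $U\to0$, every limit domain turns out to be a M\"obius image of a wedge or a strip, with angle $\arccos c$.

\idea{The sharp constant}
In each limit domain, a duality argument bounds the dissipation from below by that of the wedge flow. This forces $c$ to increase at a definite rate whenever the length scale grows, while $c$ cannot exceed $1+o(1)$. Summing from the slip length to the channel width gives the threshold. This step is a rigorous form of de Gennes's balance between the Young force and the dissipation \cite{dG}.

\idea{Construction below the threshold}
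The same maximum principle gives bounds on the normal stress that are uniform in $\lambda$. We apply Schauder's theorem to a truncated problem, and then use \eqref{eq:G} to remove the truncation.

\section{Functional Settings and Basic Estimates}

\subsection{Constants and Notation}

We write $a\lesssim b$ for $a\le Cb$. In Sections 2 and 3 the constant $C$ is absolute unless stated otherwise. Let $z=x+iy$, let $\p,\pb$ be the Wirtinger derivatives, and let $d(z)=\operatorname{dist}(z,\p\Om)$. Let $|dz|/R(z)$ be the hyperbolic metric of curvature $-1$ on the simply connected domain $\Om$. Then
\[
\Delta\log R=-R^{-2},\qquad d/2\le R\le2d,
\]
and $R/d\to1$ at boundary points near which $\p\Om$ is $C^{2,\alpha}$. For these facts and for the distortion theorems used below, see \cite{Po}.

For a real or complex function $F$, put $Q(F)=F_x^2+F_y^2-F\Delta F$. If $F$ is real and biharmonic, then
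\begin{equation}\label{eq:Q}
\nabla Q(F)=(2\nabla^2F-\Delta F\,I)\nabla F-F\nabla\Delta F,\qquad
\Delta Q(F)=2|\nabla^2F|^2-(\Delta F)^2=|4\p^2F|^2 .
\end{equation}

The real solutions of $\p^2F=0$ are the functions $F=a|z|^2+b_1x+b_2y+e$, which we call \emph{circle functions}. For these, $Q(F)=b_1^2+b_2^2-4ae$ is constant. Let $Z(F)$ be the zero set of $F/(1+|z|^2)$ on the Riemann sphere. It is a circle if $Q(F)>0$, and it is a single point if $Q(F)=0$ and $F\not\equiv0$.

We have $\p\Delta F=4\pb\p^2F$. Hence Ne\v{c}as's inequality \cite{BF} gives, for real $F$ on a bounded Lipschitz domain $D$,
\begin{equation}\label{eq:korn}
\inf\big\{\|F-F_0\|_{H^2(D)}:F_0\text{ a circle function}\big\}\le C(D)\|\p^2F\|_{L^2(D)} .
\end{equation}
The constant depends only on the Lipschitz character of $D$.

\begin{lemma}\label{lem:ahlfors}
Let $F$ be real and biharmonic in an open subset of $\Om$, with $Q(F)\le K^2$ for some $K>0$. Then $\log^+\big(|F|/(KR)\big)$ is subharmonic there.
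\end{lemma}
\begin{proof}
Where $|F|>KR$, we have $\Delta\log(|F|/R)=-Q(F)/F^2+R^{-2}>0$.
\end{proof}

\subsection{The Stream Function}

For $U\ne0$, write $u=U\nabla^\perp\psi$. If we omit the normal stress condition and the contact law from \eqref{eq:main}, what remains is the linear problem
\begin{equation}\label{eq:psi}
\left\{
\begin{aligned}
&\Delta^2\psi=0 &&\text{in }\Om,\\
&\psi=0 &&\text{on }\p\Om,\\
&\psi_{nn}=\psi_{\tau\tau} &&\text{on }\Gamma,\\
&\psi_y+\lambda\p_n\psi_y=1 &&\text{on }\Sigma_s,\\
&\psi-\psi_P\to0 &&\text{in }C^2\text{ as }x\to+\infty .
\end{aligned}
\right.
\end{equation}
Here $\psi_{nn}$ and $\psi_{\tau\tau}$ are entries of the Hessian. We call a solution \emph{regular} if $\nabla\psi$ is bounded and $\psi$ is $C^{2,\alpha}$ up to the boundary away from the contact points. The stream function of a steady solution is regular. On $\Sigma_s$ we define the friction density
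\[
\varphi=(1-\psi_y)/\lambda .
\]

\begin{proposition}\label{prop:max}
Let $\psi$ be a regular solution of \eqref{eq:psi} in any admissible domain. Then
\begin{equation}\label{eq:neumann}
\p_nQ(\psi)=0\ \text{ on }\Gamma,\qquad \p_nQ(\psi)=\psi_y\varphi\ \text{ on }\Sigma_s .
\end{equation}
Moreover $Q(\psi)\le1$ and $|\psi|\le R$ in $\Om$. In particular,
\begin{equation}\label{eq:bounds}
|\nabla\psi|\le1\ \text{ on }\Gamma\cup\Sigma_s,\qquad \varphi\ge0,\qquad |\nabla^k\psi|\le C_kd^{1-k},\qquad |Q(\psi)|\lesssim1 .
\end{equation}
\end{proposition}

\begin{proof}
Since $\Delta\psi$ is harmonic and H\"older continuous up to the boundary, $\psi\nabla\Delta\psi$ tends to zero at the boundary away from the contact points. So $Q=Q(\psi)$ is $C^1$ there, and \eqref{eq:Q} gives $\p_nQ=\psi_n(\psi_{nn}-\psi_{\tau\tau})$. This vanishes on $\Gamma$. On the walls $\psi_{\tau\tau}=0$, and it equals $\psi_y\p_n\psi_y=\psi_y\varphi$. This proves \eqref{eq:neumann}.

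The function $Q$ is bounded, because $|\psi|\le d\sup|\nabla\psi|$ and, by interior estimates, $|\Delta\psi|\lesssim d^{-1}\sup|\nabla\psi|$. At infinity,
\[
Q(\psi_P)=\frac{3(y-1)^4+1}{(2+6\lambda)^2}\le\frac1{(1+3\lambda)^2}<1 .
\]
Thus $q=(Q-1)^+$ is bounded and has bounded support. At a point of the walls where $q>0$ we have $|\psi_y|>1$, and hence $\p_nQ=\psi_y(1-\psi_y)/\lambda<0$. Multiply $\Delta Q\ge0$ by $\chi^2q$, where $\chi$ vanishes near the contact points, and integrate by parts. We obtain
\[
\int_\Om\chi^2|\nabla q|^2\le4\int_\Om q^2|\nabla\chi|^2 .
\]
Logarithmic cutoffs make the right side tend to zero. So $q$ is constant, and therefore zero.

On the boundary $Q=|\nabla\psi|^2$, which gives the first two claims in \eqref{eq:bounds}. By Lemma \ref{lem:ahlfors}, $\log^+(|\psi|/R)$ is subharmonic. It is bounded, and it tends to zero at every finite boundary point other than the two contact points. It therefore vanishes. The remaining bounds follow from $|\psi|\le2d$ and interior estimates for biharmonic functions.
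\end{proof}

\begin{lemma}\label{lem:wall}
Let $\psi$ be as in Proposition \ref{prop:max}. Let $D_r\subset\Om$ be a half-disc of radius $r$ whose flat side lies in the lower part of $\Sigma_s$. Then, uniformly in $\lambda$ and $r$,
\[
\int_{D_{r/2}}|\nabla^2\psi|^2+\int_{\p D_{r/2}\cap\{y=0\}}\varphi\,dx\lesssim1 .
\]
\end{lemma}

\begin{proof}
If $v$ vanishes on the flat side and near the round side of $D_r$, then integration by parts gives
\[
\int_{D_r}\nabla^2\psi:\nabla^2v=\int_{y=0}\varphi\,v_y\,dx .
\]
First take $v=\chi^4(\psi-y)$, with a cutoff $\chi$ equal to one on $D_{3r/4}$. The right side is $-\lambda\int\chi^4\varphi^2\le0$. Since $|\nabla\psi|\lesssim1$ and $|\psi|\lesssim r$, it follows that $\int\chi^4|\nabla^2\psi|^2\lesssim1$. Next take $v=\tilde\chi y$, with a cutoff $\tilde\chi$ supported in $\overline{D_{3r/4}}$ and equal to one on $D_{r/2}$. Since $\varphi\ge0$, this bounds the second integral.
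\end{proof}

\section{Preliminaries for the Free Surface Problem}

In this section $(\Om,u,p)$ is a steady solution with $U>0$.

\subsection{The Airy Function}

The tensor $S$ is symmetric and divergence free, so $S=\nabla^2A-\Delta A\,I$ for a real function $A$. We have $\Delta A=2p$, and hence $A$ is biharmonic. On $\Gamma$, the condition $Sn=-\kappa n$ says that $\p_\tau\nabla A=\kappa\tau=\p_\tau n$. After adding an affine function to $A$, we therefore have
\[
A=0,\qquad\nabla A=n\qquad\text{on }\Gamma .
\]
The traceless parts of $\nabla^2A$ and $\nabla u+\nabla u^T$ agree. In complex form this reads $\pb^2W=0$, where $W:=A-2iU\psi$. In particular,
\begin{equation}\label{eq:devA}
|\p^2A|=2U|\p^2\psi|,\qquad |\p^2A|+d\,|\nabla^3A|\lesssim U/d ,
\end{equation}
where the second bound uses \eqref{eq:bounds} and $\p\Delta A=4\pb\p^2A$.

\begin{lemma}\label{lem:airy}
\begin{enumerate}
\item The functions $f=\pb W$ and $\mathcal Q=Q(W)$ are holomorphic, and $\re\mathcal Q=Q(A)-4U^2Q(\psi)$. On $\Gamma$, with $n$ regarded as a complex number,
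\begin{equation}\label{eq:top}
2f=(1-2iU\psi_n)\,n,\qquad\mathcal Q=(1-2iU\psi_n)^2,\qquad|\psi_n|\le1 .
\end{equation}
\item On the lower wetted wall, $c:=A_y$ satisfies $dc/dx=U\varphi\ge0$ and $c\ge\cos\theta_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\mathcal Q=4(\p W\,\pb W-W\p\pb W)$, so $\pb f=\pb\mathcal Q=0$. On $\Gamma$ we have $W=0$ and $\nabla W=(1-2iU\psi_n)n$, which gives \eqref{eq:top}.

On the lower wall, $A_{xy}=S_{12}=-U\psi_{yy}=U\varphi$. Near the contact point $\nabla A\in W^{1,q}$ is continuous, so $c$ starts from the value $n_2=\cos\theta_0$. Finally, $\cos\theta_0=\cos\theta_e-\mathscr W(-U)\ge\cos\theta_e$.
\end{proof}

\subsection{Conformal Coordinates}

Let $\mathcal S=\{\zeta=\xi+i\eta:0<\eta<1\}$. Let $w:\mathcal S\to\Om$ be the conformal map that sends $\xi=-\infty$ to the lower contact point, $\xi=+\infty$ to infinity, and $i$ to the upper contact point. Then the line $\eta=0$ is mapped onto the lower wetted wall, and the half-line $\{\eta=1,\ \xi<0\}$ is mapped onto $\Gamma$. On that half-line $w'$ is continuous and nonzero, and $n=iw'/|w'|$.

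By reflection, $w$ is univalent on $\{|\eta|<1\}$. We define the local length scale and the friction force by
\[
\ell(\xi)=w'(\xi)>0,\qquad \mathcal F(a,b)=\int_{w(a)}^{w(b)}\varphi\,dx .
\]
From now on we regard $c$ as a function of $\xi$, so that
\begin{equation}\label{eq:cF}
c(b)-c(a)=U\mathcal F(a,b).
\end{equation}

Koebe's theorems give three facts. First, $|\ell'|\le4\ell$. Second, the half-disc of radius $\ell(\xi)/4$ centered at $w(\xi)$ lies in $\Om$. Third, for $\zeta\in\mathcal S$ with $|\re\zeta-\xi|\le T$,
\begin{equation}\label{eq:koebe}
\frac{|w(\zeta)-w(\xi)|}{\ell(\xi)}+\frac{|w'(\zeta)|}{\ell(\xi)}+\frac{\ell(\xi)}{|w'(\zeta)|}\le C_T(1-\im\zeta)^{-3}.
\end{equation}
We also have $R\circ w=|w'|\sin(\pi\eta)/\pi$.

\begin{lemma}\label{lem:strip}
\begin{enumerate}
\item $\ell(0)\gtrsim1$ and $\liminf_{\xi\to-\infty}\ell(\xi)=0$.
\item $\mathcal F(a,b)\lesssim1+b-a$.
\item If $a<b\le0$, $\chi\in C_c^2(a,b)$ and $0\le\chi\le1$, then
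\begin{equation}\label{eq:green}
\int_{\mathcal S}\chi(\xi)\,|4\p^2\psi\circ w|^2|w'|^2\,d\xi\,d\eta\le\mathcal F(a,b)+C\int|\chi''|\,d\xi .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Seen from $z_0=w(1+i/2)$, the upper wetted wall has harmonic measure in $\Om$ equal to a positive absolute constant. This is at most the harmonic measure of the upper wall in $\Pi$, which is $\im z_0/2\lesssim\ell(0)$. The second claim in (1) holds because $\int_{-\infty}^0\ell<\infty$.

Part (2) follows from Lemma \ref{lem:wall}, since a unit interval in $\xi$ is covered by boundedly many half-discs.

For (3), apply Green's formula in $\mathcal S$ to $\chi(\xi)$ and $Q(\psi)\circ w$. By \eqref{eq:Q} and \eqref{eq:neumann}, the left side of \eqref{eq:green} equals
\[
\int_{\mathcal S}\chi''\,Q(\psi)\circ w+\int_\R\chi\,\psi_y\varphi\,\ell\,d\xi .
\]
Now use $|Q(\psi)|\lesssim1$, $\psi_y\le1$ and $\varphi\ge0$.
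\end{proof}

\section{Uniform Bounds and Nonexistence above the Critical Speed}

Suppose that part (1) of Theorem \ref{thm:main} is false. Then there are steady solutions, indexed by $j$, with
\begin{equation}\label{eq:contra}
\lambda_j\to0,\qquad U_j\log(1/\lambda_j)\ge G(\theta_e)+\varepsilon .
\end{equation}
The contact law gives $\mathscr W(-U_j)\ge-2$, so $U_j$ is bounded. We may assume that $U_j\to\hat U\ge0$. In this section, constants may depend on $\theta_e$ and on the sequence of solutions, but not on $j$. We often omit the index $j$.

Let $L_j=(\log(1/\lambda_j))^{1/2}$ and $\beta_j=-L_j$. By Lemma \ref{lem:strip}(1) and $|\ell'|\le4\ell$, we have $\log\ell(\beta_j)\ge-4L_j-C$. For large $j$, let $\alpha_j$ be the largest $\xi<\beta_j$ with $\ell(\xi)=L_j\lambda_j$, and put $I_j=[\alpha_j,\beta_j]$. Then
\begin{equation}\label{eq:I}
\ell\ge L_j\lambda_j\ \text{ on }I_j,\qquad 4|I_j|\ge\log\frac{\ell(\beta_j)}{\ell(\alpha_j)}\ge(1-o(1))\log\frac1{\lambda_j}.
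\end{equation}
So on $I_j$ the local scale is much larger than the slip length, and the upper contact point is far away in the strip.

\subsection{Compactness}

Given any points $\xi_j\in I_j$, we rescale by $\ell_j=\ell(\xi_j)$:
\[
w_j(\zeta)=\frac{w(\xi_j+\zeta)-w(\xi_j)}{\ell_j},\qquad
(\psi_j,A_j)(z)=\frac{(\psi,A)\big(w(\xi_j)+\ell_jz\big)}{\ell_j}.
\]
The functions $f_j$, $\mathcal Q_j$ and $R_j$ are defined accordingly. The quantities $Q$, $c$ and $\mathcal F$ are invariant under this scaling. We call the line $\eta=1$ the \emph{top} of the strip. For large $j$, any fixed bounded part of the top is mapped by $w_j$ into the rescaled free surface.

\begin{proposition}\label{prop:compact}
The numbers $c(\xi_j)$ are bounded. Along a subsequence, $w_j\to\hat w$ locally uniformly in $\{|\eta|<1\}$, where $\hat w$ is univalent, and $(\psi_j,A_j)\to(\hat\psi,\hat A)$ smoothly inside $\hat\Om=\hat w(\mathcal S)$. The limit has the following properties.
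\begin{enumerate}
\item $|\hat\psi|\le\hat R$ and $|\nabla\hat\psi|\lesssim1$. On the wall $\hat w(\R)$, we have $\hat\psi=0$ and $\hat\psi_y=1$.
\item For each $T$, we have $|\hat A|\le C_T\hat R$ on $\hat w([-T,T]\times[1/2,1))$.
\item If $\hat A$ is a circle function, then $c(\xi_j)$ tends to the constant value of $\hat A_y$ on $\{y=0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step{Step 1 -- The Map and the Stream Function}
The convergence of $w_j$ follows from \eqref{eq:koebe}, and that of $\psi_j$ from Proposition \ref{prop:max}. Near each point of the wall, $\psi_j$ is bounded in $H^2$ by Lemma \ref{lem:wall}. The same lemma shows that the $L^1$ norm of $1-\p_y\psi_j$ on a fixed wall segment is $O(\lambda_j/\ell_j)$, which tends to zero. This proves (1).

\step{Step 2 -- Bounds up to the Free Surface}
Put
\[
M_j=1+\max_{|\zeta-i/2|\le1/4}|A_j\circ w_j|,\qquad\mathcal B=(-2T,2T)\times(1/4,1),\qquad T\ge1 .
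\]
Interior estimates bound $A_j$, $\nabla A_j$ and $\nabla^2A_j$ at $w_j(i/2)$ by $CM_j$. We integrate the bound \eqref{eq:devA} for $\nabla^3A_j$ along images of paths in $\mathcal S$, using \eqref{eq:koebe}. This shows that $A_j/M_j$ is locally bounded in $\hat\Om$. It also gives an absolute constant $m$ such that, after composition with $w_j$,
\begin{equation}\label{eq:poly}
\frac{|A_j|}{M_jR_j}+\frac{|f_j|}{M_j|w_j'|}+\frac{|\mathcal Q_j|}{M_j^2}\le C_T(1-\eta)^{-m}\qquad\text{in }\mathcal B .
\end{equation}

On the top, $|\mathcal Q_j|\le1+4U_j^2$ by \eqref{eq:top}. Lemma \ref{lem:two}, applied to $\log^+(|\mathcal Q_j|/M_j^2)$, therefore gives $|\mathcal Q_j|\le C_TM_j^2$ on $[-T,T]\times[1/2,1]$. Since $T$ is arbitrary, there is $K=K(T)\ge1$ such that
\[
Q(A_j)=\re\mathcal Q_j+4U_j^2Q(\psi_j)\le K^2M_j^2\qquad\text{in }\mathcal B .
\]
By Lemma \ref{lem:ahlfors}, $\log^+\big(|A_j|/(KM_jR_j)\big)$ is subharmonic in $\mathcal B$. It vanishes on the top, where $|A_j|/R_j\to1$. A second application of Lemma \ref{lem:two} gives
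\begin{equation}\label{eq:AR}
|A_j|\le C_TM_jR_j\qquad\text{on }w_j([-T,T]\times[1/2,1)).
\end{equation}

\step{Step 3 -- Boundedness of $M_j$}
Suppose that $M_j\to\infty$ along a subsequence. By \eqref{eq:devA}, a further subsequence of $A_j/M_j$ converges to a nonzero circle function $F$. Then $\mathcal Q_j/M_j^2$ converges to the constant $Q(F)$. Its values on the top tend to zero, so $Q(F)=0$ by \eqref{eq:poly} and Lemma \ref{lem:trace}. Thus $Z(F)$ is a single point.

As $\eta\to1$, the point $\hat w(\zeta)$ approaches $\p\hat\Om\cup\{\infty\}$, so $\hat R/(1+|z|^2)\to0$ at $z=\hat w(\zeta)$. By \eqref{eq:AR}, $|F|\le C_T\hat R$ near the top. Hence
\begin{equation}\label{eq:toZ}
\hat w(\xi+i\eta)\to Z(F)\quad\text{on the sphere as }\eta\to1,\text{ locally uniformly in }\xi .
\end{equation}
A univalent map cannot have a constant boundary value along a segment, so this is a contradiction. Therefore $M_j$ is bounded, a subsequence of $A_j$ converges, and (2) follows from \eqref{eq:AR}.

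\step{Step 4 -- The Values on the Wall}
Let $D$ be the half-disc of radius $1/8$ centered at the origin. By Lemma \ref{lem:wall} and \eqref{eq:devA}, $\p^2A_j$ is bounded in $L^2(D)$. By \eqref{eq:korn} and the interior bounds, $A_j$ is bounded in $H^2(D)$. Hence $\p_yA_j\to\hat A_y$ in $L^2$ on the flat side of $D$. Each of these traces is monotone, so its value $c(\xi_j)$ at the origin lies between its averages over the two halves of the flat side. This proves (3). It also proves that $c(\xi_j)$ is bounded, since the argument applies to every subsequence.
\end{proof}

The points $\xi_j\in I_j$ were arbitrary, so we conclude that
\begin{equation}\label{eq:cbdd}
\sup_j\sup_{I_j}|c|<\infty .
\end{equation}

\subsection{Classification of the Limits}

We write $\Sch w=(w''/w')'-\frac12(w''/w')^2$ for the Schwarzian derivative.

\begin{proposition}\label{prop:class}
In the setting of Proposition \ref{prop:compact}, assume that $\hat U=0$ or that $\hat\psi=y$. Then there is $\vt\in[0,\pi]$ such that
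\[
\Sch\hat w=-\vt^2/2,\qquad(\log\hat w')'\le\vt\ \text{ on }\R .
\]
If $\hat U=0$, then $c(\xi_j)\to\cos\vt$. If $\hat\psi=y$, then $\lim c(\xi_j)\le-1$.
\end{proposition}

\begin{proof}
\step{Step 1 -- The Top Is Mapped into a Circle}
In both cases $\hat U\p^2\hat\psi=0$, so $\hat A$ is a circle function by \eqref{eq:devA}. The limit of $\mathcal Q_j$ is then a constant, with real part $Q(\hat A)-4\hat U^2Q(\hat\psi)$. On the top, $1-4U_j^2\le\re\mathcal Q_j\le1$. Since $Q(y)=1$, Lemma \ref{lem:trace} gives
\begin{equation}\label{eq:QA}
Q(\hat A)=1\ \text{ if }\hat U=0,\qquad Q(\hat A)\ge1\ \text{ if }\hat\psi=y .
\end{equation}
Thus $Z=Z(\hat A)$ is a circle. As in \eqref{eq:toZ}, Proposition \ref{prop:compact}(2) shows that $\hat w\to Z$ at the top. By the reflection principle, $\hat w$ extends meromorphically across the top. If $\hat\psi=y$, then $|y|\le\hat R$ shows in the same way that the top is mapped into $\R\cup\{\infty\}$. In both cases, therefore, $\hat U\hat\psi$ vanishes on the image of the top.

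\step{Step 2 -- The Sign of $\hat A$}
By \eqref{eq:top}, $\re\big(2f_j/(iw_j')\big)=1/|w_j'|>0$ on the top. By \eqref{eq:poly} and Lemma \ref{lem:trace}, the limit is nonnegative at every point of the top where $\hat w$ is finite and $\hat w'\ne0$. At such a point the limit equals $\p_n\hat A/|\hat w'|$, where $n=i\hat w'/|\hat w'|$. Since $|\nabla\hat A|^2=Q(\hat A)$ on $Z$, we find
\begin{equation}\label{eq:sign}
\nabla\hat A=Q(\hat A)^{1/2}\,n .
\end{equation}

It follows that $\hat w$ is locally univalent on the top. Indeed, univalence in $\mathcal S$ allows only critical points of order two. Near such a point, two adjacent segments of the top would cover the same arc of $Z$ with opposite normals, which contradicts \eqref{eq:sign}.

\step{Step 3 -- The Schwarzian Is Constant}
The function $\Sch\hat w$ is holomorphic on $\overline{\mathcal S}$, and it is real on both boundary lines because these are mapped into circles. By reflection it extends to an entire function with period $2i$.

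Kraus's bound for univalent functions \cite{Po} gives $|\Sch\hat w|\le6(1-|\eta|)^{-2}$ for $|\eta|<1$. Hence $|\Sch\hat w|\le6|1-\eta|^{-2}$ for $0\le\eta\le2$. For each real $a$, apply the maximum principle on $[a-1,a+1]\times[0,2]$ to
\[
\big((\zeta-a-i)^2-1\big)^2\,\Sch\hat w .
\]
This function is bounded on the boundary of the rectangle by an absolute constant. It follows that $\Sch\hat w$ is bounded, and so it is a real constant.

A positive constant would make $\hat w$ a real M\"obius transform of $\tan(k\zeta)$, which has poles on $\R$. Therefore $\Sch\hat w=-\vt^2/2$ for some $\vt\ge0$.

\step{Step 4 -- Conclusion}
If $\vt=0$, then $\hat w$ is a M\"obius map with no pole on $\R$, so $\hat w=\zeta$. If $\vt>0$, then
\[
\hat w=\frac{a_1e^{\vt\zeta}+a_2}{a_3e^{\vt\zeta}+a_4}
\]
with real coefficients. Univalence for $|\eta|<1$ gives $\vt\le\pi$, and the absence of poles on $\R$ gives $a_3a_4\ge0$. Hence, on $\R$,
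\[
(\log\hat w')'=\vt\Big(1-\frac{2a_3e^{\vt\xi}}{a_3e^{\vt\xi}+a_4}\Big)\le\vt .
\]

For $0<\vt<\pi$, the domain $\hat\Om$ is a wedge or a circular cap with angle $\vt$. Evaluating \eqref{eq:sign} at a finite vertex gives $\hat A_y=Q(\hat A)^{1/2}\cos\vt$ on $\{y=0\}$. The same formula holds for the strip ($\vt=0$, $n=e_2$) and for the half-plane ($\vt=\pi$, $n=-e_2$). If $\hat\psi=y$, the top is mapped into $\R\cup\{\infty\}$, so $\vt=\pi$. The claims about $c(\xi_j)$ now follow from \eqref{eq:QA} and Proposition \ref{prop:compact}(3).
\end{proof}

\subsection{Dissipation Estimates}

For $0<\vt<\pi$, define
\begin{equation}\label{eq:k}
k(\vt)=\frac1{G'(\vt)}=\frac{2\sin\vt}{\vt-\sin\vt\cos\vt},\qquad \mathcal D(\vt)=\vt\,k(\vt)\sin\vt .
\end{equation}
The function $\mathcal D$ extends continuously to $\vt=0$, with $\mathcal D(0)=3$.

\begin{lemma}\label{lem:diss}
In the setting of Proposition \ref{prop:compact}, assume that $\Sch\hat w=-\vt^2/2$ with $0\le\vt\le\theta_e$. Then for $T\ge4$,
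\[
\liminf_{j\to\infty}\mathcal F(\xi_j,\xi_j+T)\ge\mathcal D(\vt)\,T-C,
\]
where $C$ depends only on $\theta_e$.
\end{lemma}

\begin{proof}
Let $\Psi=(\hat\psi\circ\hat w)/|\hat w'|$. By Proposition \ref{prop:compact}(1), the functions $\Psi$ and $\nabla\Psi$ are bounded, $\Psi=0$ on both boundary lines, and $\Psi_\eta=1$ on $\eta=0$. A direct differentiation gives the transformation rule
\[
\Psi_{\zeta\zeta}+\tfrac12(\Sch\hat w)\Psi=(\p^2\hat\psi\circ\hat w)\,(\hat w')^{3/2}\,(\overline{\hat w'})^{-1/2}.
\]
Taking the real part of four times the left side, we obtain
\[
|4\p^2\hat\psi\circ\hat w|\,|\hat w'|\ge|E|,\qquad E:=\Psi_{\xi\xi}-\Psi_{\eta\eta}-\vt^2\Psi .
\]

Let $s(\eta)=\sin(\vt(1-\eta))/\sin\vt$, with $s=1-\eta$ if $\vt=0$. Then
\[
s''+\vt^2s=0,\qquad s(0)=1,\qquad s(1)=0,\qquad\int_0^1s^2\,d\eta=\frac1{\mathcal D(\vt)} .
\]
Choose $\chi\in C_c^2(0,T)$ with $0\le\chi\le1$, $\int\chi\ge T-2$ and $\int|\chi''|\lesssim1$. Integrate by parts on $\{\eta<1-t\}$ and let $t\to0$. The boundary terms at the top vanish in the limit, because $s$ and $\Psi$ tend to zero there and $\nabla\Psi$ is bounded. We obtain
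\[
\int_{\mathcal S}\chi\,sE=\int_\R\chi+\int_{\mathcal S}\chi''s\Psi\ge T-C .
\]
By the Cauchy--Schwarz inequality, $\int_{\mathcal S}\chi E^2\ge\mathcal D(\vt)T-C$. The lemma follows from \eqref{eq:green} and Fatou's lemma.
\end{proof}

\subsection{Proof of Nonexistence}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
\step{Step 1 -- The Speed Is Small}
We claim that there are $T_0,\delta_0>0$ such that, for all large $j$,
\begin{equation}\label{eq:lower}
\mathcal F(a,a+T_0)\ge\delta_0\qquad\text{whenever }[a,a+T_0]\subset I_j .
\end{equation}
If not, then along a subsequence there are intervals in $I_j$ whose lengths tend to infinity and whose friction forces tend to zero. Apply Proposition \ref{prop:compact} at their midpoints. Using wider and wider cutoffs in \eqref{eq:green}, for which $\int|\chi''|\to0$, we find that $\p^2\hat\psi=0$. The conditions on the wall then give $\hat\psi=y$. By Proposition \ref{prop:class}, $\lim c(\xi_j)\le-1$. This contradicts $c\ge\cos\theta_e>-1$ and proves \eqref{eq:lower}.

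From \eqref{eq:cF}, \eqref{eq:cbdd} and \eqref{eq:lower} we get $U_j\delta_0(|I_j|/T_0-1)\le C$. Therefore
\begin{equation}\label{eq:UI}
U_j|I_j|\le C_1 .
\end{equation}
Since $|I_j|\to\infty$, we conclude that $\hat U=0$.

\step{Step 2 -- The Estimate on One Window}
Fix $T\ge4$. For $a\in I_j$, put $\vt_a=\arccos\min\{c(a),1\}$, which lies in $[0,\theta_e]$. We claim that, as $j\to\infty$ and uniformly for $a\in I_j$,
\begin{equation}\label{eq:window}
\log\frac{\ell(a+T)}{\ell(a)}\le\vt_aT+o(1),\qquad\mathcal F(a,a+T)\ge\mathcal D(\vt_a)T-C-o(1),
\end{equation}
with $C$ independent of $T$. Suppose that one of these fails along a sequence $a=\xi_j$. Propositions \ref{prop:compact} and \ref{prop:class} give a subsequence with $\vt_{\xi_j}\to\vt$ and $\log\hat w'(T)-\log\hat w'(0)\le\vt T$. Lemma \ref{lem:diss} gives the lower bound on $\mathcal F$ along the same subsequence. This is a contradiction.

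Define $\mathcal G(c)=G(\arccos c)$ for $-1<c\le1$, and $\mathcal G(c)=0$ for $c\ge1$. This function is $C^1$, nonnegative and nonincreasing. By \eqref{eq:k},
\[
\mathcal G'(c(a))=-\vt_a/\mathcal D(\vt_a).
\]
By Lemma \ref{lem:strip}(2), the increment $c(a+T)-c(a)=U_j\mathcal F(a,a+T)$ is $O(U_jT)$, which tends to zero. Hence \eqref{eq:window} gives
\begin{equation}\label{eq:onewindow}
\mathcal G(c(a))-\mathcal G(c(a+T))
=U_j\mathcal F(a,a+T)\Big(\frac{\vt_a}{\mathcal D(\vt_a)}+o(1)\Big)
\ge U_j\Big(\log\frac{\ell(a+T)}{\ell(a)}-C-o(1)\Big).
\end{equation}

\step{Step 3 -- Synthesis}
Starting from $\alpha_j$, divide $I_j$ into consecutive windows of length $T$ and a remainder of length less than $T$. On the remainder, $\log\ell$ changes by at most $4T$. We sum \eqref{eq:onewindow} over the windows, and use $\mathcal G(c(\alpha_j))\le G(\theta_e)$ together with \eqref{eq:I} and \eqref{eq:UI}. This gives
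\[
G(\theta_e)\ge U_j\Big((1-o(1))\log\frac1{\lambda_j}-4T\Big)-\frac{C_1(C+o(1))}{T}.
\]
Let $j\to\infty$, and then let $T\to\infty$. We obtain $\limsup U_j\log(1/\lambda_j)\le G(\theta_e)$, which contradicts \eqref{eq:contra}.
\end{proof}

\section{Construction of Steady Solutions below the Critical Speed}

Throughout this section, $\Lambda:=U\log(1/\lambda)$ lies in $[-\Lambda_0,G(\theta_e)-\varepsilon]$. In particular $U\to0$ as $\lambda\to0$. The contact law then defines an angle $\theta_0$ that tends to $\theta_e$.

Choose $\delta\in(0,\pi/6)$ so that $G^{-1}([\varepsilon,G(\theta_e)+\Lambda_0])\subset[3\delta,\pi-3\delta]$. Let $\mathcal T$ be a smooth odd function with $|\mathcal T|\le\cos\delta$ and $\mathcal T(b)=b$ for $|b|\le\cos2\delta$. Constants in this section may depend on $\delta$ and $\mathcal T$.

Our unknown is a function $b\in C[0,2]\cap C^{1,1/2}_{loc}(0,2)$ with $b(2-y)=-b(y)$. It determines a symmetric admissible domain by
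\[
\theta=\arccos\mathcal T(b),\qquad X(y)=\int_0^y\cot\theta,\qquad\Om=\{(x,y)\in\Pi:x>X(y)\}.
\]
On $\Gamma$ we have $n=(-\sin\theta,\cos\theta)$ and $\kappa=\frac{d}{dy}\cos\theta$. For $0<y\le1$, we put $J_y=[y/2,3y/2]$ and
\[
\nn{F}_y=y\sup_{J_y}|F|+y^{3/2}[F]_{C^{1/2}(J_y)} .
\]

\subsection{Elliptic Estimates in a Given Domain}

Given a solution $\psi$ of \eqref{eq:psi}, let $v=\nabla^\perp\psi$ and let $P$ satisfy $\nabla P=\Delta v$. We regard the normal stress
\[
N=P-2\,n\cdot(\nabla v)n\qquad\text{on }\Gamma
\]
as a function of $y$, and we fix the constant in $P$ by $N(1)=0$. The pair $(u,p)=(Uv,\,UP+p_0)$ satisfies the normal stress condition exactly when
\begin{equation}\label{eq:normal}
\kappa=UN+p_0 .
\end{equation}

\begin{lemma}\label{lem:linear}
There are $\gamma\in(0,1/2)$ and $K_0$, and for each $M\ge1$ a constant $K(M)$, with the following property. Suppose that $\lambda M$ is small and that $\nn{b'}_y\le1+My$ for $0<y\le1$. Then \eqref{eq:psi} has a unique weak solution. It is regular, $\nabla v$ and $P$ lie in $L^q$ near the contact points for some $q>2$, the function $N$ is even about $y=1$, and
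\begin{equation}\label{eq:N}
\nn{N}_y\le K_0\,\omega(y)+K(M)\,y,\qquad\omega(y):=\min\{1,(y/\lambda)^\gamma\}.
\end{equation}
\end{lemma}

\begin{proof}
\step{Step 1 -- Weak Solutions and Local Regularity}
A weak solution is a function $\psi$ that differs from $\chi(x)\psi_P$ by an element of $H^2\cap H^1_0(\Om)$, where $\chi$ is a cutoff to large $x$, and that satisfies
\begin{equation}\label{eq:weak}
\re\int_\Om4\p^2\psi\;\overline{4\p^2\phi}=\frac1\lambda\int_{\Sigma_s}(1-\psi_y)\phi_y
\end{equation}
for all real $\phi\in H^2\cap H^1_0(\Om)$ with bounded support.

A circle function that vanishes on a wall segment is a multiple of $y$ or of $2-y$. If it also vanishes at a point off that wall, it is zero. Hence \eqref{eq:korn} and the trace theorem, applied on pieces of $\Om$ of unit length, give $\|\phi\|_{H^2}\lesssim\|\p^2\phi\|_{L^2}$ for $\phi\in H^2\cap H^1_0$. The Lax--Milgram lemma gives existence and uniqueness. By uniqueness, $\psi$ is odd about $y=1$, so $N$ is even. Local estimates at the flat walls give the convergence to $\psi_P$ in $C^2$.

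On $\Gamma$, the condition $\psi=0$ gives $\psi_{\tau\tau}=\kappa\psi_n$. So the natural boundary condition reads $\Delta\psi=2\kappa\psi_n$. We apply the Dirichlet estimates for the Laplacian \cite{GiT} alternately to $\psi$ and to the harmonic function $\Delta\psi$, starting from Caccioppoli's inequality. This gives local $C^{2,1/2}$ bounds on $\psi$ up to $\Gamma$ in terms of $\sup|\psi|$. Since $P-i\Delta\psi$ is holomorphic, we also get local $C^{1/2}$ bounds on $P$ modulo constants. At scale $y$, these estimates give
\begin{equation}\label{eq:local}
\nn{N-N(y)}_y\le Cy^{-1}\sup\big\{|\psi(z)|:\ y/4<\im z<7y/4,\ \operatorname{dist}(z,\Gamma)<y\big\}.
\end{equation}
The constant depends only on the geometry at scale $y$. It is therefore independent of $M$ for $y\le1/M$, and it never depends on $\lambda$.

\step{Step 2 -- Decay at the Contact Points}
Let $e(r)=\int_{\Om\cap B_r}|\p^2\psi|^2$, where $B_r$ is centered at the lower contact point and $r\le\lambda$. We test \eqref{eq:weak} with $\chi^4\psi$, for a cutoff $\chi$ between $B_r$ and $B_{2r}$. Since $(1-\psi_y)\psi_y\le1/4$, we obtain
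\begin{equation}\label{eq:cacc}
e(r)\lesssim\int_{\Om\cap(B_{2r}\setminus B_r)}\Big(\frac{|\nabla\psi|^2}{r^2}+\frac{\psi^2}{r^4}\Big)+\frac r\lambda .
\end{equation}

The shell in \eqref{eq:cacc} lies in a uniformly Lipschitz subdomain of $\Om\cap(B_{Kr}\setminus B_{r/K})$, where $K=K(\delta)$, whose boundary contains a piece of the wall and a piece of $\Gamma$. For example, one may take a shell of the function $\max\{x-X(y),y\}$. Since $\psi$ vanishes on both pieces, the argument of Step 1 bounds the integral in \eqref{eq:cacc} by $C(e(Kr)-e(r/K))$. Filling the hole, we get
\[
e(r/K)\le\nu\,e(Kr)+Cr/\lambda\qquad\text{for some }\nu<1 .
\]
Iteration gives $e(r)\lesssim(r/\lambda)^{2\gamma}(1+e(\lambda))$ for some $\gamma\in(0,1/2)$. By the local estimates on each shell,
\begin{equation}\label{eq:corner}
|z|^{-1}|\psi|+|\nabla\psi|+|z|\,|\nabla^2\psi|\lesssim(|z|/\lambda)^\gamma\,(1+e(\lambda))^{1/2}\qquad\text{for }|z|\le\lambda .
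\end{equation}

In particular $\nabla\psi$ is bounded, so $\psi$ is regular. Also $\nabla v$ and $P$ are $O(|z|^{\gamma-1})$, which gives the required integrability. Proposition \ref{prop:max} now applies. It gives $|\nabla\psi|\lesssim1$ and $|\psi|\le2d$, and then \eqref{eq:cacc} gives $e(\lambda)\lesssim1$.

\step{Step 3 -- The Normal Stress}
By \eqref{eq:corner} and $|\psi|\le2d$, the right side of \eqref{eq:local} is at most $C\omega(y)$. We sum the oscillations of $N$ along the points $y_i=(3/2)^iy$, up to the point $1$ where $N$ vanishes. Since $\omega(y_i)/y_i\le(3/2)^{i(\gamma-1)}\omega(y)/y$, the terms with $y_i\le1/M$ contribute at most $C\omega(y)/y$. The remaining terms contribute a constant that depends only on $M$. This proves \eqref{eq:N}.
\end{proof}

\subsection{The Fixed Point}

Let $M=3+K_0\max\{\Lambda_0,G(\theta_e)\}$. Let $\mathcal K$ be the set of functions $b$ as above that satisfy
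\[
b(0)=\cos\theta_0,\qquad\nn{b'}_y\le My+K_0|U|\,\omega(y)\quad\text{for }0<y\le1 .
\]
This set is convex, and it contains a linear function. It is compact in $C[0,2]$, because $\omega(y)/y$ is integrable. For small $\lambda$, Lemma \ref{lem:linear} applies to every $b\in\mathcal K$. We define
\[
\tilde b(y)=\cos\theta_0+\int_0^y(UN+p_0),\qquad p_0=-\cos\theta_0-U\int_0^1N .
\]
Then $\tilde b$ is odd about $y=1$. By \eqref{eq:N}, for small $\lambda$,
\[
|p_0|+|U|K(M)\le1+K_0|U|\Big(\log\frac1\lambda+\frac1\gamma\Big)+2|U|K(M)\le M .
\]
Using \eqref{eq:N} again, we conclude that $\tilde b\in\mathcal K$.

The map $b\mapsto\tilde b$ is continuous. Indeed, if $b_i\to b$ in $\mathcal K$, then the graphs converge in $C^1[0,2]$ and in $C^2_{loc}(0,2)$. The bounds in the proof of Lemma \ref{lem:linear} are uniform in $i$, so every limit of the stream functions is a weak solution in the limit domain. By uniqueness, $N_i\to N$ locally uniformly. By \eqref{eq:N} and dominated convergence, $\tilde b_i\to\tilde b$ uniformly.

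Schauder's theorem now provides $b\in\mathcal K$ with
\begin{equation}\label{eq:fixed}
b'=UN+p_0,\qquad b(0)=\cos\theta_0,\qquad b(1)=0,\qquad|p_0|\le M .
\end{equation}
If $|b|\le\cos2\delta$, then $b=\cos\theta$, and \eqref{eq:fixed} is exactly \eqref{eq:normal} together with the contact law. It remains to prove this bound.

\subsection{The Cox--Voinov Law}

\begin{lemma}\label{lem:inner}
Let $b_j$ be fixed points for parameters $\lambda_j\to0$. If $y_j\to0$ and $y_j/\lambda_j\to\infty$, then
\[
y_jN_j(y_j)-k(\theta_j(y_j))\sin\theta_j(y_j)\to0 .
\]
\end{lemma}

\begin{proof}
Pass to a subsequence with $\theta_j(y_j)\to\vt\in[\delta,\pi-\delta]$, and rescale by $y_j$ about the lower contact point. For each $t>0$ we have $\nn{b_j'}_{ty_j}\to0$. So the rescaled domains converge to the wedge of angle $\vt$, and their free surfaces converge locally in $C^2$.

By Proposition \ref{prop:max}, Lemma \ref{lem:wall} and the local estimates near $\Gamma$, the stream functions converge along a subsequence to a biharmonic function $\hat\psi$. This function vanishes on both sides of the wedge. It satisfies $\hat\psi_y=1$ on the wall and $\hat\psi_{nn}=\hat\psi_{\tau\tau}$ on the other side. The integrals of $|\nabla^2\hat\psi|^2$ over the dyadic shells are uniformly bounded. The wedge flow $\psi_\vt$ of Appendix \ref{app:wedge} has the same properties.

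Let $\phi=\hat\psi-\psi_\vt$, and let $E(r)$ be the integral of $|\p^2\phi|^2$ over $\{1/r<|z|<r\}$. The boundary conditions for $\phi$ are homogeneous. The argument in Step 2 of Lemma \ref{lem:linear}, with a cutoff at both ends, gives $E(r/K)\le\nu E(Kr)$ for large $r$, with $\nu<1$. So $E$ either vanishes or grows at least like a positive power of $r$. Since $E(r)\lesssim\log r$, it vanishes. Thus $\phi$ is a circle function that vanishes on both sides of the wedge, and $\phi=0$.

By \eqref{eq:wedgeN}, for each fixed $t>1$,
\[
y_j\big(N_j(y_j)-N_j(ty_j)\big)\to(1-1/t)\,k(\vt)\sin\vt .
\]
By \eqref{eq:N}, $y_j|N_j(ty_j)|\le K_0/t+K(M)y_j$. We conclude by letting $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Define the Lipschitz function $H(b)=k(\theta)\sin\theta$, where $\theta=\arccos\mathcal T(b)$. Let $B$ solve
\[
B'=H(B),\qquad B(0)=\cos\theta_e .
\]
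Since $G'=1/k$, for $t\in[-\Lambda_0,G(\theta_e)-\varepsilon]$ we have
\begin{equation}\label{eq:B}
B(t)=\cos G^{-1}\big(G(\theta_e)-t\big),\qquad|B(t)|\le\cos3\delta .
\end{equation}
We compare a fixed point $b$ with $B$ in three regions. Let $L$ be large. Below, $o(1)$ refers to $\lambda\to0$ with $L$ fixed, and $\epsilon(L)$ denotes quantities that tend to zero as $L\to\infty$.

\step{Step 1 -- The Slip Region}
For $y\le L\lambda$, the definition of $\mathcal K$ gives
\[
|b(y)-\cos\theta_0|\le ML\lambda+K_0|U|(\gamma^{-1}+\log L)=o(1).
\]

\step{Step 2 -- The Intermediate Region}
For $L\lambda\le y\le1/L$, Lemma \ref{lem:inner} gives $|yN-H(b)|\le\epsilon(L)$. The quantity $|U|\log(1/\lambda)$ is bounded, and $p_0$ contributes at most $M/L$ to $b$ in this region. Hence \eqref{eq:fixed} and Step 1 give
\[
\Big|b(y)-\cos\theta_e-U\int_\lambda^yH(b(y'))\,\frac{dy'}{y'}\Big|\le\epsilon(L)+o(1).
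\]
Gronwall's inequality in the variable $|U|\log(y/\lambda)$ yields
\[
\big|b(y)-B\big(U\log(y/\lambda)\big)\big|\le\epsilon(L)+o(1).
\]

\step{Step 3 -- The Outer Region}
For $1/L\le y\le1$, the bound \eqref{eq:N} gives $b'=p_0+o(1)$. Also $b(1)=0$ and $U\log(y/\lambda)=\Lambda+o(1)$. Matching with Step 2 at $y=1/L$, we find $|p_0+B(\Lambda)|\le\epsilon(L)+o(1)$.

\step{Step 4 -- Synthesis}
Since $L$ is arbitrary, the three steps show that
\[
\sup_{0<y\le1}\Big|b(y)-(1-y)\,B\big(U\log^+(y/\lambda)\big)\Big|\to0\qquad\text{as }\lambda\to0,
\]
uniformly in the allowed range of $\Lambda$. By \eqref{eq:B}, $|b|<\cos2\delta$ for small $\lambda$. The truncation is therefore inactive, and we have a steady solution in the sense of Definition \ref{def:sol}.

Finally, $\cos\theta(y)\to(1-y)\cos\theta_{app}$ and $\kappa\to-\cos\theta_{app}$ locally uniformly in $(0,2)$, where $\cos\theta_{app}=B(\Lambda)$. This is the asserted convergence to a circular arc.
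\end{proof}

\appendix

\section{Two Lemmas from Function Theory}

Let $\mathcal B=(-2T,2T)\times(1/4,1)$, with $T\ge1$.

\begin{lemma}\label{lem:two}
Let $v$ be subharmonic in $\mathcal B$ and continuous on $\overline{\mathcal B}$. Suppose that $v\le K$ on the top side, and that $v\le K+K\log\frac1{1-\eta}$ on the other three sides. Then $v\le C_TK$ on $[-T,T]\times[1/2,1]$.
\end{lemma}

\begin{proof}
Seen from a point of $[-T,T]\times[1/2,1)$, harmonic measure has a uniformly bounded density on the other three sides. The function $\log\frac1{1-\eta}$ is integrable on those sides.
\end{proof}

\begin{lemma}\label{lem:trace}
Let $h_j$ be holomorphic in $\mathcal B$ and continuous up to the top side, with $|h_j|\le K(1-\eta)^{-m}$ for an integer $m$. Suppose that $h_j\to h$ locally uniformly in $\mathcal B$, and that $h$ extends holomorphically across an open segment of the top side. Then $h_j\to h$ on that segment in the sense of distributions.
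\end{lemma}

\begin{proof}
Let $H_j$ be the primitive of $h_j$ of order $m+2$ that vanishes to that order at $i/2$. The derivatives $H_j'$ are uniformly bounded in $\mathcal B$. Hence $H_j$ converges uniformly on $\overline{\mathcal B}$ to the corresponding primitive of $h$. Now differentiate $m+2$ times along the segment.
\end{proof}

\section{The Wedge Flow}\label{app:wedge}

We recall the flow of \cite{Mo,HS}. In polar coordinates $(r,t)$ on the wedge $0<t<\vt$, let
\[
\psi_\vt=r\,g(t),\qquad g(t)=\frac{k(\vt)}2\Big(\frac{\vt\sin t}{\sin\vt}-t\cos(\vt-t)\Big).
\]
Then $g(0)=g(\vt)=0$, $g'(0)=1$, and $g''+g=-k(\vt)\sin(\vt-t)$. The only nonzero entry of the Hessian in the polar frame is $(g''+g)/r$. So $\psi_\vt$ is biharmonic, and its Hessian vanishes on the side $t=\vt$. The pressure is determined up to a constant by $P-i\Delta\psi_\vt=k(\vt)e^{i\vt}/z$. On the side $t=\vt$, the normal stress is therefore, up to a constant,
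\begin{equation}\label{eq:wedgeN}
N=\frac{k(\vt)}r=\frac{k(\vt)\sin\vt}{y}.
\end{equation}

\end{document}
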